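\documentclass[a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate,1]{label=(\roman*), font=\normalfont}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\supp}{supp}

\title{Stabilizers in minimal flows of diffeomorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a topological analogue of the Stuck--Zimmer theorem for the Polish group of smooth diffeomorphisms of a closed connected manifold $M$. A minimal action of this group on a compact space either factors through the mapping class group, or is a bundle over $M$ on which the group acts locally, or is free on a comeager set. No metrizability or finite-dimensionality is assumed. As a consequence, if $\dim M\geq 2$, the group acts generically freely on its Furstenberg boundary. The proof rests on an approximate commutator lemma in which metric entropy takes the place of local compactness.
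\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a topological group. A \emph{$G$-flow} is a continuous action of $G$ on a non-empty compact Hausdorff space, and it is \emph{minimal} if all orbits are dense. We call a flow \emph{generically free} if the points with trivial stabilizer form a comeager set. This paper concerns the stabilizers that occur in minimal flows.

For locally compact groups, the question is part of the theory of \emph{uniformly recurrent subgroups} (URSs) of Glasner and Weiss \cite{GW15}. The generic stabilizers of a minimal flow determine a URS, and Matte Bon and Tsankov \cite{MT20} proved that every URS is obtained in this way. Their result contains Veech's theorem \cite{Vee77} on the existence of free flows. What is left, for a given group, is to classify its URSs, the model being the theorem of Stuck and Zimmer \cite{SZ94} on measure-preserving actions in higher rank. This has been done for lattices in higher rank simple Lie groups \cite{BH21} and for various countable groups of homeomorphisms. For example, Le Boudec and Matte Bon \cite{LM18} showed that a non-trivial minimal flow of Thompson's group $T$ is generically free or factors onto the circle.

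Without local compactness, there is no compact Hausdorff Chabauty space to work in, and the picture can be quite different. The group $\Homeo_+(S^1)$ has only two minimal flows, a point and the circle \cite{Pes98}. The homeomorphism group of the Cantor set acts minimally on the space of maximal chains of closed sets \cite{GW03}, with large generic stabilizers that do not arise from points of the Cantor set. We show that groups of smooth diffeomorphisms, in contrast, are as rigid as Thompson's group.

Throughout, $M$ is a closed connected smooth manifold of dimension $d\geq 1$, and $G$ is an open subgroup of the Polish group $\Diff^\infty(M)$, for instance the whole group or its identity component $G^0$. For an open set $W\subseteq M$, let $G(W)$ be the group of diffeomorphisms that are joined to the identity by a smooth isotopy with compact support in $W$. We say that a $G$-flow $X$ is \emph{local} if there is a continuous equivariant map $\pi\colon X\to M$ such that $G(M\setminus\{\pi(x)\})$ fixes $x$ for every $x\in X$. Examples are $M$ itself and the projectivized tangent bundle.

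\begin{theorem}\label{t:main}
Let $G$ be an open subgroup of $\Diff^\infty(M)$ and let $X$ be a minimal $G$-flow. Then exactly one of the following holds:
\begin{enumerate}
\item $G^0$ acts trivially on $X$;
\item $X$ is local;
\item $X$ is generically free.
\end{enumerate}
\end{theorem}

The flows in (i) are the minimal flows of the discrete group $G/G^0$. Those in (ii) are bundles over $M$, induced from the minimal flows of a discrete extension of a group of infinite jets (Proposition~\ref{p:local}). Thus, for $G=G^0$, as soon as a non-meager set of points have non-trivial stabilizer, \emph{every} point is fixed by all isotopies supported away from some point of $M$.

The third case occurs in dimension at least two, even among \emph{boundaries}, that is, minimal strongly proximal flows.

\begin{cor}\label{c:boundary}
If $d\geq2$, then $G$ has a generically free metrizable boundary. In particular, it acts generically freely on its Furstenberg boundary and on its universal minimal flow.
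\end{cor}

For countable groups, the existence of a generically free boundary characterizes $C^*$-simplicity \cite{KK17}. No non-trivial connected Lie group has one, since its Furstenberg boundary is a homogeneous space with cocompact amenable stabilizers. Theorem~\ref{t:main} also determines the minimal flows that are small in one of two usual senses.

\begin{cor}\label{c:small}
Let $X$ be a minimal $G$-flow on which $G^0$ acts non-trivially. If $X$ has finite covering dimension, or has a non-meager orbit, then $X$ is local. In particular, a closed cocompact subgroup of $G$ either contains $G^0$, or fixes a point $z\in M$ and contains $G(M\setminus\{z\})$.
\end{cor}

For a countable group, one starts from an element that fixes a non-empty open subset of $X$ and takes commutators with it. Here there is no such element to start from, because the stabilizers may vary continuously with the point. We only know that many of them meet a set $P$ that is bounded in the $C^k$ norm, where $k$ is at our disposal. If $k$ is much larger than $j$, then $P$ has little entropy in the $C^j$ norm. We compare this entropy with the number of diffeomorphisms that can be assembled from many small, disjointly supported pieces. The pigeonhole principle then yields commutator identities in the stabilizers, with errors so small that they remain negligible when one piece is magnified to unit size. An induction over the simplices of a triangulation turns this local information into a global statement.

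The argument uses unboundedly many derivatives, and does not apply to $\Diff^r(M)$ for finite $r$. We also do not decide whether $G$ has a flow that is free at every point, or whether case (iii) occurs for the circle.

\subsection*{Related work}
The algebraic identity in Lemma~\ref{l:algebra}, and the idea of combining it with the pigeonhole principle, come from the commutator lemmas of Le Boudec and Matte Bon \cite{LM18,LM23} for subgroups confined by a finite set; see also Zheng \cite{Zhe19}. Generic stabilizers in flows of locally compact groups are studied by Le Boudec and Tsankov \cite{LT23}, and free boundaries of non-discrete locally compact groups of homeomorphisms by Caprace, Le Boudec and Matte Bon \cite{CLM22}. For non-archimedean Polish groups, Jahel and Joseph \cite{JJ23} prove rigidity results for stabilizers of measure-preserving actions. Chen and Mann \cite{CM23} describe the orbits of actions of diffeomorphism groups on finite-dimensional manifolds, which is close in spirit to the finite-dimensional case of Corollary~\ref{c:small}. The flow of maximal chains used for Corollary~\ref{c:boundary} is due to Uspenskij \cite{Usp00}; its minimal subflows and their proximality were investigated by Gutman \cite{Gut08}.

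\section{Proof of Theorem \ref{t:main}}

\subsection{Preliminaries}
We write $[g,h]=ghg^{-1}h^{-1}$. The support $\supp g$ is the closure of the set of points moved by $g$. We use two classical facts, for which see \cite[Chapter~2]{Ban97}.
\begin{itemize}
\item \emph{Fragmentation}: $G(W\cup W')$ is generated by $G(W)$ and $G(W')$.
\item \emph{Thurston's theorem} \cite{Thu74}: if $W$ is diffeomorphic to $\R^d$, then $G(W)$ is perfect.
\end{itemize}
A \emph{cube} is the image $D$ of $[-1,1]^d$ under a smooth open embedding $\R^d\to M$. We denote its interior by $D^\circ$.

\begin{lemma}\label{l:move}
\begin{enumerate}
\item If $D$ is a cube, $W\supseteq D$ is open, and $B\subseteq D^\circ$ is open and non-empty, then $gD\subseteq B$ for some $g\in G(W)$.
\item If $D_1,\dots,D_L$ are disjoint cubes and $B_1,\dots,B_L$ are non-empty open sets, then, after renumbering the cubes, there is $g\in G^0$ with $gD_l\subseteq B_l$ for all $l$.
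\end{enumerate}
\end{lemma}
\begin{proof}
For (i), take the radial vector field that contracts $D$ to a point of $B$, cut it off outside $D$, and flow for a long time. For (ii), choose points $y_l\in D_l^\circ$. As $G^0$ is transitive on $L$-element subsets of $M$, there is $f\in G^0$ with $fy_l\in B_l$ for all $l$, after renumbering. Now use (i), in disjoint neighborhoods of the cubes, to shrink $D_l$ into $D_l^\circ\cap f^{-1}B_l$.
\end{proof}

Fix a Riemannian metric on $M$, and give $C^j(M)$ the norm $\max_{i\leq j}\sup|\nabla^i f|$. For $g\in G$, let $T_gf=f\circ g^{-1}$. Define
\[
|g|_j=\max_{i\leq j}\,\max\big(\|T_g\|_{C^i\to C^i},\|T_{g^{-1}}\|_{C^i\to C^i}\big),
\qquad
\rho_j(g,h)=\|T_g-T_h\|_{C^{j+1}\to C^j}.
\]
The function $|\cdot|_j$ is at least $1$, symmetric, submultiplicative, and non-decreasing in $j$. It is locally bounded on $G$ by the chain rule, and $\rho_j$ is a metric.

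\begin{lemma}\label{l:norms}
\begin{enumerate}
\item If $g_1,\dots,g_n$ have disjoint supports, then $|g_1\cdots g_n|_j\leq\max_i|g_i|_j$.
\item For all $a,b,g,h\in G$,
\[
\rho_j(agb,ahb)\leq|a|_{j+1}|b|_{j+1}\,\rho_j(g,h),\qquad
\rho_j(g^{-1},h^{-1})\leq|g|_{j+1}|h|_{j+1}\,\rho_j(g,h).
\]
\item If $O$ is a neighborhood of $c\in G$, then for every sufficiently large $j$, the set $O$ contains a $\rho_j$-ball centered at $c$.
\item For $k>j$ and $R\geq1$, there is $C$ such that for all $0<\eps\leq1$, the set $\{g:|g|_k\leq R\}$ can be partitioned into at most $\exp(C\eps^{-d/(k-j)})$ sets of $\rho_j$-diameter at most $\eps$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Near any point, $T_{g_1\cdots g_n}f$ coincides with $f$ or with one of the $T_{g_i}f$. The same holds for the inverse.

(ii) We have $T_{agb}-T_{ahb}=T_a(T_g-T_h)T_b$ and $T_g^{-1}-T_h^{-1}=T_h^{-1}(T_h-T_g)T_g^{-1}$.

(iii) Fix an embedding $\iota\colon M\to\R^N$. Applying $T_g-T_c$ to the coordinates of $\iota$ bounds $\|\iota g^{-1}-\iota c^{-1}\|_{C^j}$ by a constant multiple of $\rho_j(g,c)$. These distances define the topology of $G$.

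(iv) The maps $\iota g^{-1}$ with $|g|_k\leq R$ are bounded in $C^k$. Extend each $f\in C^{j+1}(M)$ to $\tilde f\in C^{j+1}(\R^N)$ by a bounded extension operator. With $\phi=\iota g^{-1}$ and $\psi=\iota h^{-1}$,
\[
T_gf-T_hf=\int_0^1 D\tilde f\big(\psi+t(\phi-\psi)\big)(\phi-\psi)\,dt .
\]
Hence $\rho_j(g,h)\leq C\|\phi-\psi\|_{C^j}$ on the set under consideration. By the theorem of Kolmogorov and Tikhomirov \cite{KT59}, a bounded subset of $C^s([0,1]^d)$, $s\geq 1$, is covered by $\exp(O(\eps^{-d/s}))$ sets of diameter $\eps$ for the supremum norm. Apply this with $s=k-j$, in finitely many charts, to the partial derivatives of $\iota g^{-1}$ of order at most $j$.
\end{proof}

\subsection{An approximate commutator lemma}
Say that $q\in G$ \emph{displaces} a set $B\subseteq M$ if $B\cap qB=\varnothing$, and that it \emph{strongly displaces} $B$ if $B$, $qB$ and $q^{-1}B$ are pairwise disjoint. Put $q_\tau=\tau^{-1}q\tau$.

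\begin{lemma}\label{l:algebra}
Let $\sigma,\tau,\sigma',\tau'\in G$ be supported in $B$. If $q$ displaces $B$, then $q_\sigma q_\tau^{-1}$ agrees with $\sigma^{-1}\tau$ on $B$. If $q$ strongly displaces $B$, then
\[
[\,q_\sigma q_\tau^{-1},\,q_{\sigma'}^{-1}q_{\tau'}]=[\,\sigma^{-1}\tau,\,\sigma'^{-1}\tau'].
\]
\end{lemma}
\begin{proof}
Elements with disjoint supports commute, so
\[
q_\sigma q_\tau^{-1}=\sigma^{-1}\tau\cdot(q\sigma\tau^{-1}q^{-1}),\qquad
q_{\sigma'}^{-1}q_{\tau'}=\sigma'^{-1}\tau'\cdot(q^{-1}\sigma'\tau'^{-1}q).
\]
The factors in parentheses are supported in $qB$ and $q^{-1}B$ respectively.
\end{proof}

\begin{defn}
Let $D$ be a cube. A \emph{splitting} of $D$ is a pair $v_0,v_1\in G$ such that $v_0D$ and $v_1D$ are disjoint subsets of $D$. A \emph{test} in $D$ is a pair $(a,b)$ of elements of $G(D^\circ)$ such that $b$ displaces $\supp a$.
\end{defn}

If $(a,b)$ is a test, then $a$ commutes with $b^{\eta}ab^{-\eta}$ for $\eta=\pm1$. It follows that
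\begin{equation}\label{eq:test}
[\,a^{\kappa},\,a^{-\alpha}b^{\eta}a^{\alpha}]=[a,b^\eta]^{\kappa}
\qquad\text{for } \kappa,\eta\in\{\pm1\},\ \alpha\in\{0,1\}.
\end{equation}

Given a splitting and a binary word $u=i_1\dots i_n$, put $v_u=v_{i_1}\cdots v_{i_n}$. The cubes $v_uD$, for $u$ of a given length, are disjoint, and $v_uD\subseteq v_wD$ if $u$ begins with $w$. Let $I_m=\{0,1\}^{3m}$. Suppose that a test $(a_u,b_u)$ in $D$ has been assigned to each $u\in I_m$. For $\alpha,\beta\in\{0,1\}^{I_m}$, we define
\begin{equation}\label{eq:sigma}
\sigma_{\alpha,\beta}=\prod_{u\in I_m}v_u\,b_u^{\beta_u}a_u^{\alpha_u}\,v_u^{-1}.
\end{equation}
The factors have disjoint supports. The essential feature of the next proposition is that $k$ is chosen before $R$.

\begin{prop}\label{p:commutator}
Let $D$ be a cube with a splitting, $\cT$ a finite set of tests in $D$, and $V$ a neighborhood of $1_G$. There is $k\in\N$ such that for every $R\geq1$, the following holds for all sufficiently large $m$.

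Assign a test $(a_u,b_u)\in\cT$ to each $u\in I_m$. Let $J\subseteq I_m$ have $4^m$ elements, and put $B=\bigcup_{u\in J}v_uD$. Let $H\leq G$ and $P\subseteq\{p:|p|_k\leq R\}$, and suppose that $\sigma_{\alpha,\beta}H\sigma_{\alpha,\beta}^{-1}$ meets $P$ for a proportion at least $1/R$ of the pairs $(\alpha,\beta)$.
\begin{enumerate}
\item If all elements of $P$ displace $B$, and $a_u^2\neq1_G$ for all $u$, then $h^2\neq1_G$ for some $h\in H$.
\item If all elements of $P$ strongly displace $B$, then there are $u\in J$ and $\eta\in\{\pm1\}$ such that $v_u^{-1}Hv_u$ meets $V[a_u,b_u^\eta]$.
\end{enumerate}
\end{prop}
\begin{proof}
By Lemma~\ref{l:norms}(iii), there are $j$ and $\delta>0$ such that
\begin{equation}\label{eq:delta}
\rho_j(g,[a,b^\eta])<\delta\implies g\in V[a,b^\eta]
\qquad\text{for all }(a,b)\in\cT,\ \eta=\pm1.
\end{equation}
Decreasing $\delta$, we may also assume that $\rho_j(1_G,c)\geq\delta$ whenever $c$ agrees on $D$ with $a^{2}$ or $a^{-2}$, for some $(a,b)\in\cT$ with $a^2\neq1_G$. To see this, evaluate $T_c-1$ on a fixed function that separates a point $y\in D$ from $a^{\pm2}y$.

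Choose $K\geq2$ with $|v_0|_{j+1}^6,|v_1|_{j+1}^6\leq K$, and then $k>j$ such that
\begin{equation}\label{eq:k}
K^{22d/(k-j)}<2 .
\end{equation}
Let $R$ be given. Below, $C$ denotes constants that depend only on the data fixed so far, and in particular not on $m$ or on the assignment of tests. We have $|v_u|_{j+1}^2\leq K^m$ for $u\in I_m$, and so $|\sigma_{\alpha,\beta}|_{j+1}\leq CK^m$ by Lemma~\ref{l:norms}(i).

\smallskip
\emph{Step 1: the pigeonhole principle.} Put $\eps=K^{-22m}$ and $s=2^m$. By Lemma~\ref{l:norms}(iv) and \eqref{eq:k}, the set $P$ can be partitioned into $N$ pieces of $\rho_j$-diameter at most $\eps$, where $\log N=o(s)$. For large $m$, we have $RN<2^s$. So there is a piece $P_0$ that meets $\sigma_{\alpha,\beta}H\sigma_{\alpha,\beta}^{-1}$ for a proportion greater than $2^{-s}$ of the pairs $(\alpha,\beta)$.

By averaging, we can freeze the coordinates $\alpha_u,\beta_u$ for $u\notin J$ in such a way that this proportion remains greater than $2^{-s}$. Let $\cA\subseteq\{0,1\}^J\times\{0,1\}^J$ be the resulting set of pairs. The bound on its size implies:
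\begin{equation}\label{eq:fibre}
\parbox{0.82\textwidth}{for any $s$ of the $2|J|$ coordinates, there are two distinct elements of $\cA$ that agree in all the other coordinates.}
\end{equation}

For $\xi\in\cA$, the element \eqref{eq:sigma} has the form $\omega\tau_\xi$. Here $\omega$ is the product over $u\notin J$, which is independent of $\xi$ and fixes $B$ pointwise, and $\tau_\xi$ is the product over $u\in J$, which is supported in $B$. Fix $p_0\in P_0$ and let $q=\omega^{-1}p_0\omega$. Then $q$ displaces, or strongly displaces, $B$ if $p_0$ does. Write $q_\xi=\tau_\xi^{-1}q\tau_\xi$. By the definition of $\cA$, there is $p_\xi\in P_0$ such that
\[
h_\xi=(\omega\tau_\xi)^{-1}p_\xi(\omega\tau_\xi)\in H .
\]
Since $q_\xi=(\omega\tau_\xi)^{-1}p_0(\omega\tau_\xi)$, we have
\[
|h_\xi|_{j+1},\ |q_\xi|_{j+1}\leq CK^{2m},\qquad \rho_j(h_\xi,q_\xi)\leq CK^{2m}\eps .
\]

Let $w(q)$ be a word of length at most $8$ in the elements $q_\xi^{\pm1}$, and let $w(h)\in H$ be the same word in the elements $h_\xi^{\pm1}$. Replace the letters one at a time and use Lemma~\ref{l:norms}(ii). Each replacement costs at most $(CK^{2m})^{9}\cdot CK^{2m}\eps$, and conjugation by $v_u$ multiplies distances by at most $K^m$. Thus, for $m$ large and all $u\in J$,
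\begin{equation}\label{eq:word}
\rho_j\big(v_u^{-1}w(h)v_u,\ v_u^{-1}w(q)v_u\big)\leq CK^{21m}\eps=CK^{-m}<\delta .
\end{equation}

\smallskip
\emph{Step 2: isolating one cube.} Partition $J$ into $s$ sets $J_1,\dots,J_s$ of size $s$. For each $r$, apply \eqref{eq:fibre} to the coordinates $\alpha_u$, $u\in J_r$. We obtain $\xi_r,\xi_r'\in\cA$ and a non-empty set $S_r\subseteq J_r$ such that
\[
\tau_{\xi_r}^{-1}\tau_{\xi_r'}=\prod_{u\in S_r}v_u\,a_u^{\kappa_u}\,v_u^{-1},\qquad \kappa_u=\pm1 .
\]

To prove (i), take $u\in S_1$ and $w(q)=(q_{\xi_1}q_{\xi_1'}^{-1})^2$. By Lemma~\ref{l:algebra}, $v_u^{-1}w(q)v_u$ agrees with $a_u^{2\kappa_u}$ on $D$. By \eqref{eq:word} and the choice of $\delta$, the element $w(h)=(h_{\xi_1}h_{\xi_1'}^{-1})^2$ is non-trivial.

To prove (ii), choose $u_r\in S_r$ for each $r$, and apply \eqref{eq:fibre} to the coordinates $\beta_{u_1},\dots,\beta_{u_s}$. We obtain $\xi,\xi'\in\cA$, with the same first component $\alpha$, and a non-empty set $S\subseteq\{u_1,\dots,u_s\}$ such that
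\[
\tau_{\xi}^{-1}\tau_{\xi'}=\prod_{u\in S}v_u\,a_u^{-\alpha_u}b_u^{\eta_u}a_u^{\alpha_u}\,v_u^{-1},\qquad\eta_u=\pm1 .
\]
Pick $r$ with $u:=u_r\in S$. Then $S\cap S_r=\{u\}$. Lemma~\ref{l:algebra} and \eqref{eq:test} give
\[
[\,q_{\xi_r}q_{\xi_r'}^{-1},\,q_{\xi}^{-1}q_{\xi'}]
=[\,\tau_{\xi_r}^{-1}\tau_{\xi_r'},\,\tau_\xi^{-1}\tau_{\xi'}]
=v_u\,[a_u,b_u^{\eta_u}]^{\kappa_u}\,v_u^{-1}.
\]
Hence $[a_u,b_u^{\eta_u}]=v_u^{-1}w(q)v_u$ for a word $w$ of length $8$. We conclude by \eqref{eq:word} and \eqref{eq:delta}.
\end{proof}

\subsection{Generic stabilizers}
For the rest of this section, $X$ is a minimal $G$-flow, and $G_x$ denotes the stabilizer of $x\in X$. For an open set $O\subseteq G$, let
\[
A(O)=\{x\in X: G_x\cap O\neq\varnothing\}.
\]
Note that $gA(O)=A(gOg^{-1})$, and that $X$ is generically free if and only if $A(G\setminus\{1_G\})$ is meager.

\begin{lemma}\label{l:baire}
Let $Y$ be a Polish space and let $A\subseteq X$ be the projection of a closed subset of $X\times Y$. If $A$ is non-meager, then finitely many translates of $A$ cover a comeager subset of $X$.
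\end{lemma}
\begin{proof}
As $Y$ is a continuous image of $\N^\N$, we may assume that $Y=\N^\N$. If $F$ is the closed set, then $A$ is the result of the Souslin operation applied to the closures of the projections of the sets $F\cap(X\times N_t)$, where $N_t$ runs over the cylinders. Hence $A$ has the Baire property \cite[Corollary~29.14]{Kec95}; this holds in any topological space. So $A$ is comeager in a non-empty open set, and by minimality finitely many translates of that set cover $X$.
\end{proof}

\begin{lemma}\label{l:point}
Let $\Omega\subseteq G$ be open, with $A(\Omega)$ non-meager. There is $p\in\Omega$ such that for every open $O\ni p$, finitely many translates of $A(O)$ cover a comeager subset of $X$.
\end{lemma}
\begin{proof}
Since $\Omega$ is Lindel\"of, there is $p\in\Omega$ such that $A(O)$ is non-meager for every open $O\ni p$. The set $A(O)$ is the projection of $\{(x,g)\in X\times O:gx=x\}$, so Lemma~\ref{l:baire} applies.
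\end{proof}

\begin{prop}\label{p:tests}
Suppose that $X$ is not generically free. Let $D$ be a cube with a splitting, $\cT$ a finite set of tests in $D$, and $V$ a neighborhood of $1_G$. Then there are $m$ and a comeager set $X_0\subseteq X$ with the following property. For every $x\in X_0$, there is $u\in I_m$ such that the stabilizer of $v_u^{-1}x$ meets $V[a,b]\cup V[a,b^{-1}]$ for all $(a,b)\in\cT$.
\end{prop}
\begin{proof}
We first describe how to meet the hypotheses of Proposition~\ref{p:commutator}, for any finite set of tests $\cT$. Let $k$ be given by that proposition, and let $p\neq1_G$ satisfy the conclusion of Lemma~\ref{l:point}. Choose a non-empty open set $B_0\subseteq M$ and an open set $O\ni p$ such that $|\cdot|_k$ is bounded on $O$ and all elements of $O$ displace $B_0$. If $p^2\neq1_G$, there is $y\in M$ for which $y,py,p^{-1}y$ are distinct; in that case we arrange that all elements of $O$ strongly displace $B_0$.

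Let $e_1,\dots,e_L\in G$ be such that $\bigcup_l e_lA(O)$ is comeager. Choose distinct binary words $w_1,\dots,w_L$ of the same length $n$. By Lemma~\ref{l:move}(ii), after renumbering the words, there is $f\in G$ with $fv_{w_l}D\subseteq e_lB_0$ for all $l$. Replacing each $e_l$ by $f^{-1}e_l$, we may assume that $v_{w_l}D\subseteq e_lB_0$. Put $P_l=e_lOe_l^{-1}$. Then $\bigcup_lA(P_l)$ is comeager, and the elements of $P_l$ displace $v_{w_l}D$, strongly if $p^2\neq1_G$.

Let $R\geq L$ bound $|\cdot|_k$ on all the $P_l$, and let $m\geq n$ be large enough for Proposition~\ref{p:commutator}. For each $l$, choose a set $J^{l}\subseteq I_m$ of $4^m$ words beginning with $w_l$. Only finitely many elements $\sigma$ arise as \eqref{eq:sigma} from assignments of tests in $\cT$. Hence
\[
X_0=\Big\{x\in X:\sigma x\in\bigcup\nolimits_lA(P_l)\text{ for all such }\sigma\Big\}
\]
is comeager. For any $x\in X_0$ and any assignment, there is $l$ such that $\sigma_{\alpha,\beta}x\in A(P_l)$ for a proportion at least $1/L$ of the pairs $(\alpha,\beta)$. Thus Proposition~\ref{p:commutator} applies with $H=G_x$, $P=P_l$ and $J=J^{l}$.

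We use this twice. First, take $p$ from Lemma~\ref{l:point} with $\Omega=G\setminus\{1_G\}$, and use a single test $(a,b)$ with $a^2\neq1_G$. Part (i) of Proposition~\ref{p:commutator} shows that $A(\Omega')$ is comeager, where $\Omega'=\{g:g^2\neq1_G\}$.

Now take $p$ from Lemma~\ref{l:point} applied to $\Omega'$, and use the given set $\cT$. Suppose that the conclusion fails for some $x\in X_0$. Then we can assign to each $u\in I_m$ a test $(a_u,b_u)\in\cT$ such that $v_u^{-1}G_xv_u$ meets neither of the sets $V[a_u,b_u^{\pm1}]$. This contradicts part (ii) of Proposition~\ref{p:commutator}.
\end{proof}

For a finite set $F\subseteq G$ and an open neighborhood $V$ of $1_G$, let
\[
X(F,V)=\bigcap_{g\in F}A(Vg).
\]

\begin{defn}
A subset $S\subseteq G$ is \emph{essential} if $X(F,V)$ is non-meager for every finite $F\subseteq S$ and every open neighborhood $V$ of $1_G$.
\end{defn}

Subsets and conjugates of essential sets are essential, and a set is essential if all its finite subsets are.

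\begin{lemma}\label{l:essential}
If $S$ is essential, then the subgroup that it generates is essential and fixes a point of $X$.
\end{lemma}
\begin{proof}
A finite subset $F'$ of $\langle S\rangle$ consists of words in a finite subset $F$ of $S$. By continuity of the group operations, for every $V'$ there is $V$ such that $X(F,V)\subseteq X(F',V')$. This proves the first claim.

The closures of the sets $X(F,V)$, for $F\subseteq S$, have the finite intersection property. Let $x$ lie in all of them. For $g\in S$, there are nets $x_i\to x$ and $g_i\to g$ with $g_ix_i=x_i$, and therefore $gx=x$.
\end{proof}

\begin{prop}\label{p:attach}
Suppose that $X$ is not generically free. Let $W\subseteq M$ be open, with $G(W)$ essential. Let $D$ be a cube that has a splitting $(v_0,v_1)$ with $v_0W=v_1W=W$. Then $G(W\cup D^\circ)$ is essential.
\end{prop}
\begin{proof}
By fragmentation and Lemma~\ref{l:essential}, it suffices to show that $F\cup F'$ is essential for all finite sets $F\subseteq G(W)$ and $F'\subseteq G(D^\circ)$.

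By Thurston's theorem, $F'$ lies in the group generated by finitely many commutators $[a_i,a_i']$ with $a_i,a_i'\in G(D^\circ)$. Let $E\subseteq D^\circ$ be a compact set containing the supports of all the $a_i$ and $a_i'$. Identifying $D^\circ$ with $\R^d$ and cutting off a long translation, we find $b\in G(D^\circ)$ such that the sets $b^nE$, $-2\leq n\leq2$, are pairwise disjoint. Let $\cT$ consist of the tests $(a_i,b)$ and $(a_i',b^2)$. For a function $\eta\colon\cT\to\{\pm1\}$, put
\[
F_\eta=\big\{[a,c^{\eta(a,c)}]:(a,c)\in\cT\big\}.
\]
The element $[a_i,b^{\pm1}]$ is the product of $a_i$ and an element supported in $b^{\pm1}E$. Likewise, $[a_i',b^{\pm2}]$ is the product of $a_i'$ and an element supported in $b^{\pm2}E$. Whatever the signs, the commutator of these two elements is $[a_i,a_i']$. Hence $F'\subseteq\langle F_\eta\rangle$ for every $\eta$, and by Lemma~\ref{l:essential} it is enough to show that $F\cup F_\eta$ is essential for some $\eta$.

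Suppose not. As there are finitely many $\eta$, there is $V$ such that all the sets $X(F\cup F_\eta,V)$ are meager. Let $m$ and $X_0$ be given by Proposition~\ref{p:tests}, and put
\[
F_1=\bigcup_{u\in I_m}v_uFv_u^{-1},\qquad V_1=\bigcap_{u\in I_m}v_uVv_u^{-1}.
\]
The $v_u$ preserve $W$, so $F_1\subseteq G(W)$, and $X_0\cap X(F_1,V_1)$ is non-meager. Let $x$ be a point of this set. Then $v_u^{-1}x\in X(F,V)$ for all $u\in I_m$, and by Proposition~\ref{p:tests}, $v_u^{-1}x\in X(F_\eta,V)$ for some $u$ and $\eta$. Thus a non-meager set is covered by the finitely many meager sets $v_uX(F\cup F_\eta,V)$, a contradiction.
\end{proof}

\subsection{Induction over a triangulation}
The splitting in Proposition~\ref{p:attach} needs only one direction in which to contract. This allows us to attach a neighborhood of any simplex of positive codimension.

\begin{prop}\label{p:puncture}
If $X$ is not generically free, then $G(M\setminus\{z\})$ is essential for every $z\in M$.
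\end{prop}
\begin{proof}
Fix a smooth triangulation of $M$ \cite{Whi40}. We claim that its $(d-1)$-skeleton has an open neighborhood $W$ such that $G(W)$ is essential. We add the simplices one at a time, in order of increasing dimension, starting from $W=\varnothing$.

Let $\Lambda$ be the subcomplex treated so far, and $W\supseteq\Lambda$ an open set with $G(W)$ essential. Let $\Delta$ be the next simplex, of dimension $n<d$, so that $\partial\Delta\subseteq\Lambda$. Identify a tubular neighborhood of $\Delta\setminus\partial\Delta$ in $M\setminus\Lambda$ with $\R^n\times\R^{d-n}$, in such a way that $\Delta\setminus\partial\Delta=\R^n\times\{0\}$. The set $\Delta\setminus W$ is a compact subset of $\R^n\times\{0\}$. Rescaling first $\R^n$ and then $\R^{d-n}$, we may assume that
\[
\Delta\setminus W\subseteq(-\tfrac12,\tfrac12)^n\times\{0\},\qquad
\big([-2,2]^n\setminus(-\tfrac12,\tfrac12)^n\big)\times[-2,2]^{d-n}\subseteq W .
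\]
(For $n=0$, the second condition is empty.) Put
\[
D=[-1,1]^d,\qquad Q=[-\tfrac12,\tfrac12]^n\times[-2,2]^{d-n},\qquad W'=W\setminus Q .
\]
Then $W'$ is open, $G(W')$ is essential, and $\Lambda\cup\Delta\subseteq W'\cup D^\circ$. Moreover,
\[
W'\cap[-2,2]^d=[-2,2]^d\setminus Q .
\]

Let $\chi$ be a smooth function supported in $(-2,2)^d$ and equal to $1$ on $D$. Let $v_0$ and $v_1$ be the maps at time $\log3$ of the flows of the two vector fields $\chi(y)(\pm1-y_d)\,\partial/\partial y_d$. On $D$, they replace $y_d$ by $(y_d\pm2)/3$, so they form a splitting of $D$. They are supported in $(-2,2)^d$ and do not change the first $n$ coordinates, so they preserve $Q$ and $W'$. By Proposition~\ref{p:attach}, $G(W'\cup D^\circ)$ is essential. This proves the claim.

Let $W$ be as in the claim. The set $M\setminus W$ meets each open $d$-simplex in a compact set, and is therefore contained in a finite union of disjoint cubes. By Lemma~\ref{l:move}(ii), for every neighborhood $B$ of $z$, there is $g\in G$ with $g(M\setminus W)\subseteq B$. Hence every finite subset of $G(M\setminus\{z\})$ is contained in a conjugate of $G(W)$, and is essential.
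\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
In cases (i) and (ii), no point has trivial stabilizer. In case (ii), $G^0$ acts non-trivially on $X$, because it does so on $M$. Thus the three cases are mutually exclusive.

Suppose that $X$ is not generically free, and consider the $G$-invariant set
\[
Z=\{(x,z)\in X\times M: G(M\setminus\{z\})\text{ fixes }x\}.
\]
It is non-empty by Proposition~\ref{p:puncture} and Lemma~\ref{l:essential}. It is closed, because an element of $G(M\setminus\{z\})$ belongs to $G(M\setminus\{z'\})$ for all $z'$ close to $z$. By minimality, $Z$ projects onto $X$.

If $(x,z)$ and $(x,z')$ belong to $Z$ for some $z\neq z'$, then by fragmentation $G^0=G(M)$ fixes $x$. The fixed point set of the normal subgroup $G^0$ is closed and invariant, so we are in case (i). Otherwise, $Z$ is the graph of an equivariant map $\pi\colon X\to M$. This map is continuous because its graph is closed and $M$ is compact, and we are in case (ii).
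\end{proof}

\section{Local flows and boundaries}

\subsection{The structure of local flows}
Fix $z\in M$, with stabilizer $G_z$. Let $N_z$ be the closure of $G(M\setminus\{z\})$. It is a normal subgroup of $G_z$, and we put $J_z=G_z/N_z$.

\begin{prop}\label{p:local}
Up to isomorphism, the minimal local $G$-flows are exactly the induced flows $G\times_{G_z}Y$, where $Y$ is a minimal $J_z$-flow.
\end{prop}
\begin{proof}
The orbit map $G\to M$, $g\mapsto gz$, is surjective and has continuous local sections. So for every $G_z$-flow $Y$, the space $G\times_{G_z}Y$ is a locally trivial bundle over $M$ with fiber $Y$, and is a $G$-flow. Its closed invariant subsets correspond to those of $Y$. It is local if $N_z$ acts trivially on $Y$.

Conversely, if $X$ is local, then $Y=\pi^{-1}(z)$ is a $J_z$-flow. The map $G\times_{G_z}Y\to X$, $[g,y]\mapsto gy$, is a continuous equivariant bijection of compact Hausdorff spaces.
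\end{proof}

\begin{remark}
The elements of $N_z$ are \emph{flat} at $z$, that is, they have the same infinite jet there as the identity. Conversely, a flat element that is $C^1$-close to the identity has the form $\exp\circ\,\zeta$, where $\exp$ is the Riemannian exponential and $\zeta$ is a small vector field vanishing to infinite order at $z$. Cutting off $\zeta$ in smaller and smaller balls around $z$ shows that this element lies in $N_z$. Thus $N_z$ is open in the group of flat elements, and the kernel of the infinite jet homomorphism on $J_z$ is discrete.

In particular, for each $k$, the group $J_z$ maps continuously onto an open subgroup of the Lie group of invertible $k$-jets at $z$. By \cite{MT20}, every URS of that subgroup is the family of stabilizers of a minimal flow, and so gives rise to a minimal local $G$-flow. Inducing the universal minimal flow of $J_z$ yields a minimal local flow that factors onto all the others. It is the analogue for $G$ of the relative universal minimal flows of \cite{MT20}.
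\end{remark}

\subsection{A generically free boundary}
Let $\Phi$ be the set of maximal chains, for inclusion, of non-empty closed subsets of $M$. With the iterated Vietoris topology, $\Phi$ is a metrizable $G$-flow \cite{Usp00}.

\begin{lemma}\label{l:chains}
If $d\geq2$ and $z\in M$, then no probability measure on $\Phi$ is invariant under $G(M\setminus\{z\})$.
\end{lemma}
\begin{proof}
Suppose that $\mu$ is such a measure. For disjoint cubes $D,E\subseteq M\setminus\{z\}$, let $[D<E]$ be the set of chains having a member that meets $D^\circ$ and is disjoint from $E$. This set is open, and it is disjoint from $[E<D]$. The sets $[D<E]$ cover $\Phi$, because every maximal chain has a member other than $\{z\}$ and $M$.

Let $D'\subseteq D$ and $E'\subseteq E$ be smaller cubes. By Lemma~\ref{l:move}(i), there are $g,h\in G(M\setminus\{z\})$ such that $gD\subseteq D'$, $gE=E$, $hE\subseteq E'$ and $hD'=D'$. Then
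\[
g[D<E]\subseteq[D'<E]\subseteq[D<E],\qquad
[D'<E]\subseteq[D'<E']\subseteq h[D'<E].
\]
By invariance of $\mu$, the sets $[D<E]$ and $[D'<E']$ differ by a null set.

Consequently, if $y\in D^\circ$ and $y'\in E^\circ$, the class of $[D<E]$ modulo null sets depends only on $(y,y')$, and is a locally constant function of this pair. As $d\geq2$, the space of ordered pairs of distinct points of $M\setminus\{z\}$ is connected. Therefore the disjoint sets $[D<E]$ and $[E<D]$ have the same class, and both are null. Finitely many of these sets cover $\Phi$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:boundary}]
Take a minimal non-empty closed convex invariant subset of the space of probability measures on $\Phi$, and let $X$ be the closure of its set of extreme points. Then $X$ is metrizable, and it is a boundary by \cite[Chapter~III, \S2]{Gla76}. By Lemma~\ref{l:chains}, none of the groups $G(M\setminus\{z\})$ fixes a point of $X$. The same is then true of every flow that factors onto $X$, in particular of the Furstenberg boundary and of the universal minimal flow. This excludes cases (i) and (ii) of Theorem~\ref{t:main} for all three flows.
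\end{proof}

\subsection{Small minimal flows}

\begin{proof}[Proof of Corollary~\ref{c:small}]
By Theorem~\ref{t:main}, it suffices to show that a generically free minimal flow $X$ is infinite-dimensional and has only meager orbits.

Disjointly supported vector fields give continuous injective homomorphisms $\R^n\to G$ for all $n$. A free orbit therefore contains a homeomorphic copy of $[0,1]^n$ for all $n$, and $X$ is infinite-dimensional.

Suppose that $X$ has a non-meager orbit. This orbit contains a point $x$ with trivial stabilizer. Let $V$ be an open neighborhood of $1_G$ on which $|\cdot|_1$ is bounded. Countably many left translates of $V$ cover $G$, so $Vx$ is non-meager. By Lemma~\ref{l:baire}, applied to the graph of the orbit map on $V$, there are $e_1,\dots,e_L\in G$ such that $\bigcup_le_lVx$ is comeager. For every $g\in G$, the non-meager set $gVx$ meets some $e_lVx$, whence $g\in e_lVV^{-1}$. It follows that $|\cdot|_1$ is bounded on $G$. This is false, as one sees from the powers of a diffeomorphism with a contracting fixed point.

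The last assertion follows by taking $X=G/H$, where $H$ is the cocompact subgroup.
\end{proof}

\end{document}
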